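# Automorphic Orbits in Torsion-free Hyperbolic Groups Are Indexed Languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the orbit of a tuple of group elements under the automorphism group, viewed as a language of normal forms. Whitehead's algorithm and its extensions decide whether an orbit contains a given tuple, but not whether it meets a given subgroup or regular set. We prove that in every torsion-free hyperbolic group, every orbit is effectively an EDT0L language, and hence an indexed (i.e., order-2) language. It follows that one can decide whether some automorphism maps a given finitely generated subgroup into a given quasiconvex subgroup. The proof treats free products by eliminating cancellations and folding trees, and one-ended factors by describing their automorphisms with equations.

## 1 Introduction

This paper is concerned with *automorphic orbits*, i.e., the sets $\{(\varphi(u_1),\dots,\varphi(u_k)) \mid \varphi\in\mathrm{Aut}(G)\}$, where $u_1,\dots,u_k$ are elements of a group $G$. Whitehead [27] showed that membership in an orbit is decidable for free groups, and Dahmani and Guirardel [9] extended this to hyperbolic groups.

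Much less is known about orbits as languages. Silva and Weil [25] asked whether one can decide if an orbit meets a given subgroup or rational subset, and solved this *mixed orbit problem* for an element of the free group of rank two. Ciobanu, Elder, and Ferov [7] showed that the primitive elements of that group form an EDT0L language. An automorphism is a composition of substitutions, so it is easy to generate some word for each member of an orbit. The difficulty lies in generating its normal form, because a grammar cannot cancel letters that it has already produced.

We solve the problem for all torsion-free hyperbolic groups, including closed hyperbolic surface groups and their free products. We show that the shortlex normal forms of any orbit are generated by an EDT0L system, which can be computed from the tuple. EDT0L systems are special order-2 grammars, so the usual algorithms for such grammars apply to orbits. For example, one can decide whether some automorphism maps $u_1,\dots,u_k$ into given quasiconvex subgroups.

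The proof has two levels. For a one-ended group, we describe the automorphisms by equations with subgroup constraints and apply a theorem of Ciobanu and Elder [6]. For a free product, an automorphism may involve arbitrarily many different elements of the factors. We show that these elements can be produced in independent batches of bounded size. The tools for this are an elimination process in the style of Makanin [19] and Rips [4], and Stallings folds [26].

Section 2 gives the definitions and states the main theorem. Section 3 derives what we need from [6]. Sections 4 and 5 describe the elimination and folding processes, and Section 6 combines them. Section 7 proves the result on one-ended groups that is used in Section 3. Related work is discussed in Section 8, and Section 9 closes the paper.

## 2 Preliminaries

We fix notation for grammars and groups, then state the main theorem and outline its proof.

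### 2.1 EDT0L Systems and Order-2 Grammars

**Definition 1 (EDT0L relation).** An *EDT0L system* over $\Sigma$ consists of a finite alphabet $C\supseteq\Sigma$, a tuple $(z_1,\dots,z_k)$ of words over $C$, and a finite automaton whose transitions are labelled by endomorphisms of $C^*$ that fix $\Sigma$. An accepting run with labels $h_1,\dots,h_n$ *produces* the tuple $(h_n(\cdots h_1(z_j)\cdots))_{j\le k}$. The produced tuples that lie in $(\Sigma^*)^k$ form an *EDT0L relation*, or an *EDT0L language* if $k=1$.

By recording in the state which letters currently occur, we can ensure that every accepting run produces a tuple over $\Sigma$.

EDT0L languages are indexed [1, 22]. Indeed, reading a run backwards gives an order-2 grammar with one non-terminal for each state and one parameter of type $\mathtt o\to\mathtt o$ for each letter. In particular, emptiness and finiteness are decidable [1, 13]. The following closure properties are standard (cf. [10, 22]).

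**Lemma 2.** *The following hold effectively.*

1. *$R$ is an EDT0L relation if and only if $\{w_1\#\cdots\#w_k\mid (w_1,\dots,w_k)\in R\}$ is an EDT0L language.*
2. *EDT0L relations are closed under finite unions and projections. EDT0L languages are closed under rational partial functions, and in particular under intersection with regular languages.*
3. *We still obtain only EDT0L relations if a transition may replace some letters simultaneously by the components of any tuple from a given EDT0L relation.*

*Proof.* For any morphism $\eta$ from terminal words to a finite monoid, the automaton can guess at each step the $\eta$-value of the final image of each letter. It checks the guesses from one step to the next.

For the nontrivial direction of (1), let $\eta$ count the symbols $\#$ up to $k$. Introduce a letter for each $\#$-free piece of the final image of each letter.

For a rational function in (2), take a trim unambiguous transducer that reads one letter per step, and let $\eta$ be its transition morphism. Annotate each letter with a pair of transducer states. The guesses determine the intermediate states uniquely, so the substitutions remain deterministic. Unions and projections are immediate.

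For (3), insert a copy of the system for the given relation, over fresh letters. ∎

### 2.2 Hyperbolic Groups and Free Products

Throughout, $G$ is a fixed torsion-free hyperbolic group. For a finite, ordered, symmetric generating set, $\mathrm{nf}(g)$ denotes the shortlex least word for $g$. These words form a regular language, and so do the normal forms of the elements of a quasiconvex subgroup [12].

**Proposition 3 (Sela [24]).** *Every surjective endomorphism of a torsion-free hyperbolic group is an automorphism.*

Fix a Grushko decomposition
$$G=G_1*\cdots*G_p*F(X).$$
Each $G_i$ is one-ended, torsion-free, and hyperbolic. Automorphisms permute the conjugacy classes of the $G_i$. Hence the subgroup $\mathrm{Aut}_0(G)$ that preserves each class has finite index. For $\varphi\in\mathrm{Aut}_0(G)$ there are $c_i\in G$ and $\theta_i\in\mathrm{Aut}(G_i)$ with
$$\varphi(g)=c_i\,\theta_i(g)\,c_i^{-1}\qquad(g\in G_i).\tag{1}$$

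A *syllable* is an element of $X^{\pm1}$ or a nontrivial element of some $G_i$; in the latter case it has *colour* $i$. Every element of $G$ is uniquely a reduced product of syllables. Until the end of Section 6, we use a generating set consisting of $X^{\pm1}$ and generators of the $G_i$. Then $\mathrm{nf}(g)$ is the concatenation of the normal forms of the syllables of $g$.

In a graph, every edge $e$ has a reverse $\bar e$. Let $\mathcal C$ be the Cayley graph of $G$ with respect to all syllables. Its edges of colour $i$ form a clique on each coset $gG_i$. Replacing each clique by a star, whose centre has colour $i$, gives the Bass–Serre tree $T$. The group $G$ acts freely on the unoriented edges of both $\mathcal C$ and $T$. Any two vertices $\alpha,\beta$ of $\mathcal C$ are joined by a unique geodesic $[\alpha,\beta]$, which reads the syllables of $\alpha^{-1}\beta$.

The *hull* of a finite set $V\subseteq G$ is the subgraph of $\mathcal C$ induced on the elements of $G$ in the subtree of $T$ spanned by $V$. It is convex, and it becomes simply connected when its triangles are filled in. Its *corners* are the elements of $V$, the vertices of degree other than two, and the vertices of triangles. There are $O(|V|)$ corners, and every vertex of degree at most one is in $V$.

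### 2.3 Main Theorem

**Theorem 4.** *Let $G$ be a torsion-free hyperbolic group with any finite, ordered, symmetric generating set. There is an algorithm that, given $u_1,\dots,u_k\in G$, constructs an EDT0L system for*
$$\{(\mathrm{nf}(\varphi(u_1)),\dots,\mathrm{nf}(\varphi(u_k)))\mid\varphi\in\mathrm{Aut}(G)\}.$$

**Corollary 5.** *For such a group $G$, the following problems are decidable.*

1. *Given $u_1,\dots,u_k$ and regular languages $L_1,\dots,L_k$, is there an automorphism $\varphi$ with $\mathrm{nf}(\varphi(u_j))\in L_j$ for all $j$? Are there infinitely many such tuples $(\varphi(u_j))_j$?*
2. *Given finite generating sets of a subgroup $H$ and of a quasiconvex subgroup $K$, is there an automorphism $\varphi$ with $\varphi(H)\le K$?*
3. *Given $u_1,\dots,u_k$ and integers $n_0,\dots,n_k$, does $\sum_{j\ge1} n_j|\varphi(u_j)|=n_0$ hold for all automorphisms $\varphi$? Here $|\cdot|$ denotes word length.*

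*Proof.* Item (1) follows from Lemma 2. For (2), an automaton for $\mathrm{nf}(K)$ can be computed from generators of $K$ [15], so (1) applies. For (3), substitutions act linearly on letter counts. We can therefore compute, by saturation, the affine hull of the count vectors reachable at each state. ∎

The proof of Theorem 4 runs as follows. Fix $u_1,\dots,u_k$. We call a quantity *bounded* if it has an upper bound that is computable from $u_1,\dots,u_k$ and independent of $\varphi$.

The states of our automaton are graphs of bounded size, with some additional data, and its substitutions come from maps between them. The derivation for $\varphi$ starts with a graph in which each $\varphi(u_j)$ is already read as a reduced product of syllables. The cancellations are recorded separately, as equalities between paths. We first eliminate these equalities, and then fold what remains onto $T/G$. Neither process cancels anything in the output paths, and both keep the graph bounded up to subdivision. Conversely, every accepting run defines a surjective endomorphism, which is an automorphism by Proposition 3.

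## 3 Corollaries of Ciobanu and Elder's Results

Ciobanu and Elder [6] proved that the solutions of a finite system of equations over a hyperbolic group, written as tuples of shortlex normal forms, form an effectively constructible EDT0L language.

For a hyperbolic group $H$, consider finite systems consisting of equations with constants and constraints $y\in K$, where the $K$ are fixed quasiconvex subgroups. We call a subset of $H^m$ *definable* if it is a finite union of projections of solution sets of such systems. By the above result and Lemma 2, the normal forms of a definable set form an effectively constructible EDT0L relation.

The next theorem is proved in Section 7.

**Theorem 6.** *Let $H$ be a one-ended torsion-free hyperbolic group generated by $s_1,\dots,s_n$. Then $\{(\theta(s_1),\dots,\theta(s_n))\mid\theta\in\mathrm{Aut}(H)\}$ is definable.*

**Lemma 7.** *The normal forms of the following families of elements of $G_i$ form effectively constructible EDT0L relations.*

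1. *For a finite set $D$, the families $(\gamma_{d,d'})_{d,d'\in D}$ with $\gamma_{d,d'}\gamma_{d',d''}=\gamma_{d,d''}$. We call these* cocycles.
2. *For a finite system of equations in unknowns $\gamma_1,\dots,\gamma_m$ and a finite set $J\subseteq\{1,\dots,m\}\times G_i$, the solutions for which some $\theta\in\mathrm{Aut}(G_i)$ satisfies $\gamma_j=\theta(g)$ for all $(j,g)\in J$.*

*Proof.* Both sets are definable. For (2), write each $\theta(g)$ as a word in the images of the generators and use Theorem 6. ∎

## 4 Band Elimination

### 4.1 Complexes and Moves

**Definition 8 (complex).** A *complex* $\mathcal X$ is a finite connected graph with a base vertex and the following data.

- A set of paths called *sections*, which together use each unoriented edge at most once.
- A set of *bands* $(P,Q)$. The *sides* $P$ and $Q$ are nonempty paths with the same origin and the same terminus. Each side is a subpath of a section or of its reverse. Sections that contain no side are discarded.
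- A set of closed paths of length three, called *relators*.
- For each $i\le p$, a vertex $w_i$ and a set of loop edges at $w_i$, called *$i$-loops*. For each syllable $g\in G_i$ of some $u_j$, one $i$-loop is designated $a_g$.

We write $\simeq$ for homotopy of paths when the two sides of each band are declared equal and the relators are declared trivial. The resulting fundamental group is $\pi(\mathcal X)$.

We use the following *moves*. Each comes with a substitution that sends edges to paths and commutes with reversal.

- **Subdivision.** Replace an edge $e$ by a path $e_1e_2$. The edge must not be an $i$-loop or lie on a relator.
- **Smoothing.** Undo a subdivision, by $e_1\mapsto e$ and $e_2\mapsto\varepsilon$.
- **Cutting.** Take a band $(P_1P'P_2,\ Q_1Q'Q_2)$ such that $P'$ and $Q'$ have the same positive length, no edge of $P'$ lies on any other side, and $P_r$ is empty exactly when $Q_r$ is. Identify $P'$ with $Q'$ edge by edge. Delete $P'$ from its section, which falls into two parts. Replace the band by those of $(P_1,Q_1)$ and $(P_2,Q_2)$ that are nonempty.
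- **Merging.** Take a section with exactly two sides, which have the same edges and belong to different bands. Let $(P,Q)$ be one of these bands, with $P$ in that section. Provided that $P$ and $Q$ have the same length, identify them edge by edge, and delete the band and the section. The other side now runs along $Q$.

The order of the two sides of a band is immaterial. For the last two moves, the substitution is the quotient map.

**Lemma 9.** *Every move from $\mathcal X$ to $\mathcal X'$ induces a surjective homomorphism $\pi(\mathcal X)\to\pi(\mathcal X')$.*

*Proof.* This is clear for subdivision and smoothing. For cutting, the old band follows from the new ones, so we have a homomorphism.

Two vertices that are matched by the cut are the ends of $P_1P''$ and $Q_1Q''$, where $P''$ and $Q''$ are corresponding prefixes of $P'$ and $Q'$. They are joined by the path $\overline{P_1P''}\,Q_1Q''$, whose image is null-homotopic in $\mathcal X'$. Hence every closed path of $\mathcal X'$ lifts after the insertion of such paths. Merging is treated in the same way, with $P_r$ and $Q_r$ empty. ∎

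A complex is *labelled* if every edge carries a syllable, such that reverse edges carry inverse syllables, the two sides of each band read the same sequence, and each relator has a single colour and product $1$.

The *overlap graph* of a labelled complex has the unoriented edges as its vertices. It has a link between the $r$-th edges of $P$ and $Q$ for each band $(P,Q)$ and each $r$. A *skeleton* of a complex is a complex from which it can be obtained by subdivisions. Our labelled complexes will be arbitrarily large, but will have bounded skeleta.

### 4.2 The Complex of an Automorphism

**Definition 10 (start complex).** A *start complex* is a complex with closed paths $\lambda_x$ $(x\in X)$ and $p_1,\dots,p_k$ at the base vertex, and paths $t_i$ from the base vertex to $w_i$. With $\lambda_{x^{-1}}=\bar\lambda_x$ and $\lambda_g=t_ia_g\bar t_i$, we require:

- (a) $p_j\simeq\lambda_{s_1}\cdots\lambda_{s_n}$, where $s_1,\dots,s_n$ are the syllables of $u_j$;
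- (b) $\pi(\mathcal X)$ is generated by the $\lambda_x$ and the paths $t_ia\bar t_i$, where $a$ is an $i$-loop.

A *witness* consists of explicit homotopies that establish (a), and that establish (b) for the basis given by a spanning tree of the graph.

A witness can be checked mechanically. So we can list all start complexes that have bounded size and a bounded witness.

**Lemma 11.** *For every $\varphi\in\mathrm{Aut}_0(G)$, with $c_i$ and $\theta_i$ as in (1), there is a labelled start complex with the following properties.*

1. *The paths $\lambda_x$, $t_i$, and $p_j$ read the reduced syllable sequences of $\varphi(x)$, $c_i$, and $\varphi(u_j)$. The $i$-loops have colour $i$, and $a_g$ is labelled $\theta_i(g)$.*
2. *The overlap graph is a forest.*
3. *Some skeleton is a start complex of bounded size with a bounded witness.*
4. *At each vertex outside this skeleton, the two outgoing edges have different labels and do not share a colour.*

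*Proof.* Let $V$ consist of the following elements:

- $1$, the $\varphi(x)^{\pm1}$, and the $c_i$;
- $\varphi(v)$, for each suffix $v$ of the syllable sequence of some $u_j$;
- $\varphi(g)$ and $\varphi(g)c_i$, for each syllable $g\in G_i$ of some $u_j$.

Let $K$ be the hull of $V$. Let $E$ consist of the $\varphi(x)^{\pm1}$ and all $\sigma\in\bigcup_i\varphi(G_i)$ with $\sigma K\cap K\neq\emptyset$.

The set $E$ is bounded. Indeed, the nearest-point projection to the clique $c_iG_i$ commutes with $\varphi(G_i)$, and it maps $K$ into $K$ because $c_i\in K$. So any $\sigma\in E\cap\varphi(G_i)$ maps one of the at most $|V|$ vertices of $K\cap c_iG_i$ to another, and this determines $\sigma$.

Let $K^+$ be the hull of $V\cup EV$, and let $M$ be the set of its corners that lie in $K$. This set is bounded and contains the corners of $K$. A vertex of $K$ outside $M$ has exactly two edges in $K^+$, and it belongs to none of the sets $\sigma V$. Therefore:

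$(*)$ If a vertex of $K$ outside $M$ lies in $\sigma K$, where $\sigma\in E$, then so do both of its edges.

*Construction.* The sections are the arcs into which $M$ cuts $K$. The relators are the triangles of $K$. There are two kinds of bands.

For $x\in X$, let $D_x=K\cap\varphi(x)^{-1}K$, and let $M_x$ be the set of vertices $\alpha\in D_x$ with $\alpha\in M$ or $\varphi(x)\alpha\in M$. By $(*)$, the convex graph $D_x$ is cut by $M_x$ into arcs with ends in $M_x$. For each such arc $A$, add the band $(A,\varphi(x)A)$. Identify $\alpha$ with $\varphi(x)\alpha$ for every $\alpha\in M_x$.

For $i\le p$, cut $K$ into arcs at the bounded set $M_i=K\cap\varphi(G_i)M$. By $(*)$, if $\sigma\in\varphi(G_i)$ maps one edge of an arc $A$ into $K$, then $\sigma A$ is again an arc. Choose one arc $A$ from each class of translates, and add a band $(A,\sigma A)$ for every other member $\sigma A$ of the class. Identify any two vertices of $M_i$ that lie in the same $\varphi(G_i)$-orbit.

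The graph of the complex is $K$ with these identifications. The base vertex is the class of $1$, and $w_i$ is the class of $c_i$. The edges of $K$ in the clique $c_iG_i$ have become loops at $w_i$; these are the $i$-loops. Put
$$\lambda_x=[1,\varphi(x)],\qquad t_i=[1,c_i],\qquad p_j=[1,\varphi(u_j)],\qquad a_g=[c_i,\varphi(g)c_i].$$
As skeleton vertices, take the classes of the vertices in $M$, $M_x$, $\varphi(x)M_x$, and $M_i$. Properties (1) and (4) are then immediate.

*Proof of (3).* Applying bands arc by arc gives
$$[\alpha,\beta]\simeq[\sigma\alpha,\sigma\beta]\tag{2}$$
in two cases: when $\sigma=\varphi(x)$ and $\alpha,\beta\in M_x$, and when $\sigma\in\varphi(G_i)$ and $\alpha,\beta,\sigma\alpha,\sigma\beta\in M_i$. Moreover, paths of $K$ with the same ends are homotopic, thanks to the relators.

For a suffix $sv$ of $u_j$ with first syllable $s$, we thus have
$$[1,\varphi(sv)]\simeq[1,\varphi(s)]\,[\varphi(s),\varphi(sv)]\simeq[1,\varphi(s)]\,[1,\varphi(v)].$$
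Also $[1,\varphi(x)^{-1}]\simeq[\varphi(x),1]=\bar\lambda_x$. For a syllable $g\in G_i$,
$$[1,\varphi(g)]\simeq[1,c_i]\,[c_i,\varphi(g)c_i]\,[\varphi(g)c_i,\varphi(g)]\simeq t_ia_g\bar t_i.$$
This proves (a), and shows that the paths $p_j$ are closed.

The group $\pi(\mathcal X)$ is generated by the paths $[1,\alpha][\sigma\alpha,1]$, one for each identified pair $\alpha,\sigma\alpha$. If $\sigma=\varphi(x)$, this path is homotopic to $\bar\lambda_x$ by (2). If $\sigma\in\varphi(G_i)$, let $\alpha'$ be the projection of $\alpha$ to $c_iG_i$. Applying (2) to $[\alpha',\alpha]$ shows that the path is homotopic to
$$t_i\,[c_i,\alpha']\,[\sigma\alpha',c_i]\,\bar t_i.$$
Each of the two middle paths is empty or an $i$-loop. This proves (b).

These homotopies involve boundedly many geodesics between skeleton vertices, and boundedly many applications of bands and relators. So they give a bounded witness in the skeleton.

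*Proof of (2).* Each link of the overlap graph is a translation by $\varphi(s)$ for a syllable $s$. Suppose that there is an embedded cycle. A link for $x$ cannot be followed by a link for $x^{-1}$, or conversely, since they would be the same link. The links of colour $i$ form disjoint stars. Hence they do not make up the whole cycle, and a maximal run of them joins two different edges, so its product in $G_i$ is nontrivial.

The cycle therefore reads a nonempty reduced product $g\neq1$ such that $\varphi(g)$ fixes an unoriented edge of $\mathcal C$. This is impossible. ∎

### 4.3 Eliminating the Bands

**Lemma 12.** *The labelled complex of Lemma 11 can be turned into a labelled complex $\mathcal Y$ without bands, by cuts and merges that preserve labels. This process is realized by a sequence of moves on skeleta of bounded size, whose substitutions send each $p_j$ exactly to its image path. The last skeleton satisfies property (4) of Lemma 11.*

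*Proof.* Call an edge *free* if it lies on exactly one side. Given a free edge on a side $P$, let $P'$ be the maximal subpath of $P$ through that edge that consists of free edges. We can cut along $P'$ and the corresponding part $Q'$ of the other side. While a band remains, we proceed as follows.

1. If a section with at most two sides has a free edge, cut there.
2. Otherwise, if some section has at most two sides, then it has two sides with the same edges. They belong to different bands, because the overlap graph has no cycle. Merge there.
3. Otherwise, cut at any free edge. One exists, since a finite forest with a link has a leaf.

A cut deletes leaves of the overlap graph, and a merge contracts links, so the overlap graph remains a forest. Each step reduces the number of edges, so the process terminates.

*The number of bands.* Let $d(A)$ be the number of sides in a section $A$, and put
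$$\tau=\sum_A\max(0,\ d(A)-2).$$
A merge does not increase $\tau$. Neither does a cut in which $P_1$ or $P_2$ is empty.

Consider a cut in which both are nonempty. Replacing $Q$ by $Q_1$ and $Q_2$ increases $\tau$ by at most one. After that, the section of $P$, with $d$ sides, falls into parts with $d_1+d_2=d+1$ sides. By the maximality of $P'$, each $P_r$ overlapped another side before the cut. That side does not meet $P'$, so it, or what remains of it, lies in the same part as $P_r$. Thus $d_1,d_2\ge2$, and the contribution of the section drops by one.

So $\tau$ never increases. The same argument shows that a cut with both $P_1$ and $P_2$ nonempty needs at least three sides in the section. Hence only case 3 can increase the number of bands, and then only by one. In case 3 there are at most $3\tau$ sides in total. If there are $b$ bands initially, then $\tau\le2b$, so there are never more than $3b+1$ bands.

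*The size of the skeleta.* Suppose that a step identifies two paths of length $m$, and that $\rho$ of the paths $P_1,P_2$ are nonempty; for a merge, $\rho=0$. The step removes $m$ edges and at most $m-1+\rho$ vertices, and it changes the number of bands by $\rho-1$. So the Euler characteristic of the graph plus the number of bands never decreases. The Euler characteristic is therefore bounded below.

Call a vertex *pinned* if it is the image of a vertex of the initial skeleton. Every other vertex has two outgoing edges as in Lemma 11(4), and so has degree at least two. It follows that the vertices of degree other than two are bounded in number and in degree. As skeleton vertices, take these, the pinned vertices, and the ends of all sides and sections. This gives a bounded skeleton that satisfies property (4).

To realize a step on skeleta, first subdivide so that the ends of $P'$ and $Q'$ are vertices. These two paths have no common edge, so boundedly many further subdivisions make their vertices correspond. Then cut or merge, and smooth. The image of $p_j$ reads a reduced sequence, so it never backtracks. Smoothing therefore also sends it exactly to its image. ∎

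## 5 Folding

This section handles graphs without bands. It is here that the unboundedly many syllables from the $G_i$ are produced.

**Definition 13 (pattern).** A *pattern* is a finite connected graph with a base vertex, in which some other vertices have a colour in $\{1,\dots,p\}$. For each $i$, exactly one vertex of colour $i$ is *principal*. The other coloured vertices are *ordinary*. A *turn* is a pair $(d,d')$ of edges leaving the same ordinary vertex. The *letters* of a pattern are its oriented edges and its turns.

A *valuation* $\ell$ maps the letters to $G$, such that $\ell(\bar d)=\ell(d)^{-1}$ and the turns at each ordinary vertex of colour $i$ form a cocycle in $G_i$. A *value* of a path $d_1\cdots d_n$ is a product $\ell(d_1)\gamma_1\ell(d_2)\cdots\gamma_{n-1}\ell(d_n)$, where

- $\gamma_r=1$ at an uncoloured vertex;
- $\gamma_r=\ell(\bar d_r,d_{r+1})$ at an ordinary vertex;
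- $\gamma_r$ is any element of $G_i$ at the principal vertex of colour $i$.

The valuation is *generating* if every element of $G$ is a value of a closed path at the base vertex.

We use the following moves on patterns. Letters that are not mentioned are sent to their evident counterparts.

- **Subdivision.** Insert a new vertex, uncoloured or ordinary, into an edge $d$. Substitute $d\mapsto d_1d_2$ or $d\mapsto d_1(\bar d_1,d_2)d_2$, respectively, and likewise for $\bar d$.
- **Smoothing.** Undo a subdivision. Send $d_1$ to $d$, and erase $d_2$ and the turns at the removed vertex.
- **Pruning.** Remove an edge $d$ leading to a vertex of degree one that is neither principal nor the base vertex. Erase $d$, $\bar d$, and the turns at that vertex. In the turns at the origin of $d$, replace $d$ by one fixed other edge.
- **Folding.** Take edges $d,d'$ from a vertex $z$ to different vertices $y,y'$. We require that $y,y'$ are both uncoloured, or that they have the same colour and $z$ is uncoloured. Identify $d$ with $d'$ and $y$ with $y'$. If $y'$ is principal of colour $i$, so is the new vertex, and the turns at $y$ are replaced by the normal forms of *any* cocycle in $G_i$.

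The last replacement is allowed in an EDT0L system by Lemmas 2(3) and 7(1). The next lemma shows that the cocycle can be chosen independently of the rest of the derivation.

**Lemma 14.** *Let a move from $\Lambda$ to $\Lambda'$ have substitution $h$. If $\ell'$ is a generating valuation of $\Lambda'$, then $\ell=\ell'\circ h$ is a generating valuation of $\Lambda$.*

*Proof.* In each case, $\ell$ is a valuation by the definition of $h$. For the first three moves, closed paths of $\Lambda'$ lift with the same values.

For a fold, lift a closed path edge by edge. Where the lifted edges do not meet, insert $\bar d\,d'$ or its reverse. This path has $1$ as a value, because $\ell(d)=\ell(d')$, and $\ell(d,d')=1$ if $z$ is ordinary.

If $y$ and $y'$ are both ordinary, the cocycle identity shows that the turns at the two ends of the inserted path multiply to the original turn. If $y'$ is principal, insert such paths so that every visit to the new vertex lifts to a path through $y'$. The turns at $y$ contribute elements of $G_i$, for which we compensate by the choice of the element at $y'$. ∎

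A *tree over $T$* is a $G$-tree $S$ with finite quotient, together with an equivariant graph morphism $f\colon S\to T$ and a base vertex over $1$, such that every $G_i$ fixes a vertex of $S$. Vertices inherit their colours from $T$.

Edge stabilizers in $S$ are trivial, so a nontrivial element fixes at most one vertex. Hence every nontrivial vertex stabilizer is a conjugate of some $G_i$, and there is one orbit of such vertices for each $i$. With these as principal vertices, $S/G$ is a pattern.

Consider a path in $S$ from the base vertex to one of its translates, whose image in $T$ is a geodesic. Its *spelling* lists its edges in $S/G$. It also contains the turn at each ordinary vertex, and, at each principal vertex, the normal form of the syllable read there in $T$.

**Lemma 15.** *Let $S$ be a tree over $T$, and suppose that smoothing $S/G$ yields a pattern $\Lambda$ of bounded size. Then a sequence of moves on patterns of bounded size leads from $\Lambda$ to $T/G$. Its substitutions send the smoothed spelling of every path as above to the spelling of its image in $T$.*

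*Proof.* If $S/G$ can be pruned, remove the corresponding orbit of leaves from $S$. A path with geodesic image does not visit them.

Otherwise, suppose that $f$ is not injective. Then two different edges $d,d'$ from a vertex $z$ to vertices $y,y'$ have the same image. They lie in different orbits, since $G$ acts freely on the edges of $T$. So do $y$ and $y'$. Indeed, if $y'=gy$, then $g$ fixes $f(y)$. Thus $g$ is conjugate into some $G_i$ and is elliptic in $S$. It then fixes the midpoint $z$ between $y$ and $gy$, which gives $gd=d'$, a contradiction.

Identifying $d$ with $d'$ equivariantly gives another tree over $T$ [3, 26]. On the quotient, this is a folding move. If $y'$ is principal, choose the cocycle whose values are the elements of $G_i$ read in $T$ at the turns at $y$. Then spellings are sent to spellings.

Each step removes an edge of $S/G$. At the end $f$ is injective. It is also surjective, because the orbit of $1$ spans $T$.

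The first Betti number of $S/G$ never changes. Pruning does not increase the number of vertices of degree one, a fold creates at most one, and we fold only when no pruning is possible. So smoothing as far as possible always gives a bounded pattern. On these patterns, each step is realized by at most three subdivisions, one pruning or fold, and some smoothings. ∎

## 6 Proof of the Main Theorem

We need one more move, which takes a complex without bands to a pattern.

**Coning.** Choose edge-disjoint connected subgraphs, called *blocks*, and give each a colour. We require that each relator lies in a block, and that for each $i$ one block of colour $i$, called *principal*, contains $w_i$ and all $i$-loops.

Delete the edges of the blocks. For each block $B$, add a vertex of its colour, principal if $B$ is, with an edge $d_y$ to every vertex $y$ of $B$. For an edge $e$ of $B$ from $y$ to $y'$, substitute
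$$e\mapsto\begin{cases}\bar d_y\,(d_y,d_{y'})\,d_{y'}&\text{if $B$ is not principal,}\\ \bar d_y\ \mathrm{nf}(\gamma_e)\ d_{y'}&\text{if $B$ is principal.}\end{cases}$$
For the principal block of colour $i$, we allow any family $(\gamma_e)_e$ in $G_i$ such that:

- $\gamma_{\bar e}=\gamma_e^{-1}$;
- the product along each relator in the block is $1$;
- for some $\theta_i\in\mathrm{Aut}(G_i)$, we have $\gamma_{a_g}=\theta_i(g)$ for all designated loops $a_g$ with $g\in G_i$.

This replacement is allowed by Lemmas 2(3) and 7(2).

We now define the EDT0L system. Apart from an initial and a final state, its states are the complexes and patterns within a suitable bound, up to isomorphism. Its transitions are the following.

- From the initial state, choose a bounded start complex with a bounded witness, and send the $k$ start letters to $p_1,\dots,p_k$.
- Between complexes and patterns, perform any of the moves.
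- From the pattern $T/G$, go to the final state. Send the loops to the letters of $X^{\pm1}$ and erase the edges incident with principal vertices.

There are finitely many states and transitions, and they can be listed effectively.

**Lemma 16 (soundness).** *Every generated tuple represents $(\psi(u_1),\dots,\psi(u_k))$ for some $\psi\in\mathrm{Aut}(G)$.*

*Proof.* Fix an accepting run. At each stage, assign to each letter the element of $G$ represented by its final image. On $T/G$ this valuation is generating. By Lemma 14, so is the valuation $\ell'$ of the pattern obtained by coning.

Let $\ell$ be the assignment on the complex $\mathcal Y$ just before coning. It sends the relators to $1$, by the cocycle identity and the conditions on $\gamma$. Put $z_i=\ell'(d_{w_i})$, where the edge comes from the principal block of colour $i$. Then $\ell(a)=z_i^{-1}\gamma_az_i$ for each $i$-loop $a$.

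A passage from $y$ to $y'$ through the new vertex of a non-principal block has the same value as a path inside that block. For a principal block, any value of such a passage is the product of three factors: the value of a path in the block from $y$ to $w_i$, an element of $z_i^{-1}G_iz_i$, and the value of a path in the block from $w_i$ to $y'$. Hence $G$ is generated by $\ell(\pi(\mathcal Y))$ and the groups
$$\ell(t)\,z_i^{-1}G_iz_i\,\ell(t)^{-1},$$
where for each $i$ we take any one path $t$ from the base vertex to $w_i$.

Let $\ell_0$ be the assignment on the start complex $\mathcal X$. By Lemma 9, it defines a homomorphism on $\pi(\mathcal X)$ with image $\ell(\pi(\mathcal Y))$. Put $c_i'=\ell_0(t_i)z_i^{-1}$, and define an endomorphism $\psi$ of the free product $G$ by
$$\psi(x)=\ell_0(\lambda_x)\quad(x\in X),\qquad\psi(g)=c_i'\,\theta_i(g)\,c_i'^{-1}\quad(g\in G_i).$$
By condition (a), the $j$-th output word represents $\ell_0(p_j)=\psi(u_j)$. The image of $\psi$ contains each $c_i'G_ic_i'^{-1}$, and by condition (b) it contains $\ell_0(\pi(\mathcal X))$. Thus $\psi$ is surjective, and it is an automorphism by Proposition 3. ∎

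**Lemma 17 (completeness).** *For a sufficiently large computable bound, the system generates $(\mathrm{nf}(\varphi(u_j)))_j$ for every $\varphi\in\mathrm{Aut}_0(G)$.*

*Proof.* Apply Lemmas 11 and 12 to reach a labelled complex $\mathcal Y$ without bands. As blocks of colour $i$, take the components of the subgraph formed by $w_i$ and the edges of colour $i$. We claim that coning them gives $S/G$ for a tree $S$ over $T$.

Enlarge $\mathcal Y$ by a loop at $w_i$ for every nontrivial element of $G_i$. Attach 2-cells for the relators, for the multiplication table of $G_i$, and for the equality of each $i$-loop with the new loop of the same label. Call the resulting 2-complex $\mathcal Y^+$.

Define a homomorphism $G\to\pi_1(\mathcal Y^+)$ by sending $x$ to the image of $\lambda_x$, and $g\in G_i$ to the loop $\theta_i(g)$ conjugated by the image of $t_i$. By (b) and Lemma 9, it is surjective. Its composite with the evaluation of labels is $\varphi$. Hence evaluation is an isomorphism $\pi_1(\mathcal Y^+)\to G$.

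Thus $G$ acts on the universal cover of $\mathcal Y^+$, whose graph maps equivariantly to $\mathcal C$. Every 2-cell lies in a component of one colour. Replacing each such component by the cone on its vertices preserves simple connectivity, and leaves a graph. This graph is therefore a tree $S$. It maps to $T$, and the cone vertices over the principal block of colour $i$ are fixed by the conjugates of $G_i$. This proves the claim.

The actual labels are an admissible choice of $(\gamma_e)_e$. With this choice, coning sends $p_j$ to the spelling of a path whose image is the geodesic from $1$ to $\varphi(u_j)$ in $T$.

It remains to perform the coning on a bounded skeleton. Two edges of the same colour can meet only at a skeleton vertex. So a block that contains a skeleton vertex consists of edges incident with skeleton vertices, and every other block is a single edge inside a skeleton edge. Subdivide so that the blocks of the first kind are subgraphs of the skeleton, and cone only these. Coning a block of the second kind would be just a subdivision. The result is therefore a bounded smoothing of $S/G$.

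Lemma 15 now leads to $T/G$, and the final transition yields $\mathrm{nf}(\varphi(u_j))$ for each $j$. ∎

*Proof of Theorem 4.* Intersect the generated relation with the regular set of tuples of normal forms. By Lemmas 16 and 17, the result contains the $\mathrm{Aut}_0(G)$-orbit of $(u_j)_j$ and is contained in its $\mathrm{Aut}(G)$-orbit. Write $\mathrm{Aut}(G)$ as a finite union of cosets $\mathrm{Aut}_0(G)\beta$, and take the union of the results for the tuples $(\beta(u_j))_j$. This proves the theorem for the generating set fixed in Section 2.2.

Normal forms of the same element over two generating sets are uniform quasigeodesics with the same ends. They therefore fellow-travel asynchronously [14]. A finite transducer that stores the word difference converts one into the other, and Lemma 2 gives the theorem for every generating set. ∎

## 7 Automorphisms of One-ended Groups

We finally prove Theorem 6. It suffices to show that a finite-index subgroup of $\mathrm{Aut}(H)$ is definable, since for fixed $\beta$, each $\theta(\beta(s_j))$ is a fixed word in $\theta(s_1),\dots,\theta(s_n)$. We use the following consequence of JSJ theory.

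**Proposition 18 (Sela [23], Bowditch [2], Levitt [18]).** *Let $H$ be a one-ended torsion-free hyperbolic group that is not a closed surface group. Then $H$ is the fundamental group of a finite graph of groups, possibly a single vertex, with infinite cyclic edge groups and quasiconvex vertex groups $H_v$. Some vertices are* surface vertices*: here $H_v$ is the fundamental group of a compact surface with nonempty boundary and negative Euler characteristic, and the incident edge groups correspond to its boundary components. The following holds.*

*For an edge $e$ leaving $v$, let $b_e\in H_v$ be the image of the generator of the edge group. Consider automorphisms $\theta_v$ of $H_v$, equal to the identity at non-surface vertices, and elements $\gamma_e\in H_v$, such that*
$$\theta_v(b_e)=\gamma_e\,b_e\,\gamma_e^{-1}.\tag{3}$$
*Applying $\theta_v$ on $H_v$ and replacing each $e$ by $\gamma_e\,e\,\gamma_{\bar e}^{-1}$ defines an automorphism of $H$. These automorphisms, composed with inner ones, form a subgroup of finite index in $\mathrm{Aut}(H)$.*

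The only condition here that is not an equation or a subgroup constraint is the bijectivity of $\theta_v$. By the following classical fact, it holds automatically.

**Lemma 19.** *At a surface vertex, every endomorphism $\theta_v$ that satisfies (3) for all incident edges is an automorphism.*

*Proof.* Let $F$ be the surface, and let $n\ge2$ be the rank of the free group $H_v$. Since $F$ is aspherical, $\theta_v$ is induced, up to conjugacy, by a self-map that is the identity on $\partial F$. The boundary map $H_2(F,\partial F;\mathbb Z/2)\to H_1(\partial F;\mathbb Z/2)$ is injective, so the self-map is nonzero on the former group.

The self-map lifts to the cover corresponding to the image of $\theta_v$. This cover must be compact, since otherwise its relative second homology vanishes. So the image has some finite index $m$, and rank $m(n-1)+1$. It is generated by $n$ elements, so $m=1$. Now apply Proposition 3. ∎

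*Proof of Theorem 6.* First suppose that $H$ is not a closed surface group. Take as unknowns the $\gamma_e$, the images under $\theta_v$ of a basis at each surface vertex, and one conjugator. Impose the equations (3), and constrain the unknowns belonging to each vertex $v$ to lie in $H_v$. The image of each $s_j$ is a fixed word in these unknowns and constants. By Lemma 19, this system defines exactly the subgroup of Proposition 18.

Now let $H$ be the fundamental group of a closed surface of Euler characteristic $\chi<0$. Let $N$ be the kernel of $H\to H_1(H;\mathbb Z/2)$. It has finite index, so it is quasiconvex. The endomorphisms $\theta$ with $s_j^{-1}\theta(s_j)\in N$ for all $j$ form a definable set, which contains a finite-index subgroup of $\mathrm{Aut}(H)$. We show that each such $\theta$ is an automorphism.

It acts as the identity on $H^1(H;\mathbb Z/2)$, where the cup product is nonzero. So it does not factor through a free group. Subgroups of infinite index in $H$ are free, and hence the image has finite index $m$. Such a subgroup needs $2-m\chi$ generators, whereas the image is generated by $2-\chi$ elements. Thus $m=1$, and $\theta$ is an automorphism by Proposition 3. ∎

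## 8 Related Work

The closest earlier results concern the free group of rank two. Silva and Weil [25] decided whether the orbit of an element meets a rational set, and Ciobanu, Elder, and Ferov [7] gave an EDT0L system for the primitive elements. In higher rank, Clifford and Goldstein [8] decided whether a finitely generated subgroup contains a primitive element. For hyperbolic groups, Dahmani and Guirardel [9] decided whether two given tuples lie in the same orbit. In the torsion-free case, this is Corollary 5(1) with singleton languages. We know of no published description of orbits as languages for hyperbolic groups in general.

For free groups, Corollary 5 also covers potential positivity and translation equivalence [16], for which algorithms were given in rank two (see Lee [17]). For translation equivalence, note that the cyclic length of $g$ is $|g^2|-|g|$.

EDT0L descriptions of solution sets are due to Ciobanu, Diekert, and Elder [5] for free groups, and to Ciobanu and Elder [6] for hyperbolic groups. They describe the images of a tuple under all *endomorphisms*. Our task has been to enforce surjectivity. Replacing modular automorphisms by conditions on the JSJ vertex groups, as in Section 7, is a familiar device in the first-order theory of hyperbolic groups; see Perin [21].

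The moves of Section 4 and the quantity $\tau$ come from Makanin's algorithm [19] and the Rips machine [4]. The construction of a band complex from a finite subtree follows Gaboriau and Levitt [11]. Folds are due to Stallings [26], and are used here in the equivariant form of Bestvina and Feighn [3]. What we add is the bookkeeping that turns these processes into substitutions on output words, together with the independence of the batches of syllables (Lemma 14).

Indexed languages have also been studied as word problems of groups. Yuyama [28] gives a recent account of that question. Mandel, Mascle, and Zetzsche [20] study downward closures of indexed languages, and Theorem 4 makes such results applicable to orbits.

## 9 Conclusion

Automorphic orbits in torsion-free hyperbolic groups are effectively EDT0L languages, and the mixed orbit problem for quasiconvex subgroups and regular sets is decidable in these groups. Our algorithm is for a fixed group, and we have not analyzed its complexity. The proof does not cover groups with torsion, where splittings over nontrivial finite subgroups would have to be handled.
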